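\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Einstein metrics and Ricci solitons]{Moment-angle manifolds and their quotients carry new Einstein metrics and Ricci solitons}
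\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57S12, 53C25, 53E20}
\keywords{moment-angle manifold, partial quotient, Einstein metric, Ricci soliton}

\begin{document}

\begin{abstract}
We construct Einstein metrics on a large family of moment-angle manifolds. The family includes connected sums of arbitrarily many products of spheres, and every finite complex has an iterated suspension which is a homotopy retract of a member. Applying the method to a partial quotient, we prove that every complex projective space of large dimension carries a shrinking Ricci soliton of positive sectional curvature which is neither Einstein nor K\"ahler.
\end{abstract}

\maketitle

\section{Introduction}

Moment-angle complexes go back to Davis and Januszkiewicz \cite{DJ} and to Buchstaber and Panov \cite{BP}. For a simplicial complex $K$ on $\{1,\ldots,m\}$ and an integer $k\ge0$, put
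\[
Z_K^k=\bigcup_{\sigma\in K}X_1\times\cdots\times X_m,
\]
where $X_j=D^{2k+2}$ for $j\in\sigma$ and $X_j=S^{2k+1}$ otherwise. Then $Z_K=Z_K^0$ is the moment-angle complex of $K$, and $Z_K^k$ is the moment-angle complex of an iterated simplicial wedge of $K$ \cite{BBCG2}. If $K$ is the boundary of a simplicial polytope, then $Z_K^k$ is a smooth intersection of real quadrics. The torus $T^m$ acts on it by scalar multiplications, and the quotient by a freely acting subtorus is called a \emph{partial quotient}.

Hasui, Kishimoto and Kizu \cite{HKK} showed that all Stiefel-Whitney classes of a moment-angle manifold vanish, and they studied these classes for partial quotients. Choi and Jang \cite{CJ} went on to show that every moment-angle manifold has a stably parallelizable smooth structure. So characteristic classes do not restrict the geometry of these manifolds, although their homology can be very complicated \cite{BoM}. On the geometric side, Bazaikin and Matvienko \cite{BaM} found metrics of positive Ricci curvature on some of them. We ask for canonical metrics. Recall that a metric $g$ on a closed manifold is a \emph{shrinking Ricci soliton} if
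\begin{equation}\label{soliton}
\Ric(g)-\tfrac12\Lie_Xg=\lambda g
\end{equation}
for a vector field $X$ and a constant $\lambda>0$. It is Einstein exactly when $X$ is a Killing field.

\begin{question}\label{question}
Which moment-angle manifolds and partial quotients carry Einstein metrics or shrinking Ricci solitons?
\end{question}

For partial quotients, examples come from K\"ahler geometry \cite{FOW,WZhu,WZ}, and there has been much recent progress in dimension four \cite{CS,LS,O}. For moment-angle manifolds themselves, we know of no earlier example other than products of spheres.

Let $K$ be the boundary of a simplicial $n$-polytope with vertices $a_1,\ldots,a_m\in\R^n$ such that $\sum a_j=0$, and let $\Gamma\subset O(n)$ be a group permuting the vertices. We say that $K$ is \emph{$\Gamma$-rigid} if the representations $\R^n$ and $\{c\in\R^m\mid\sum c_ja_j=0\}$ of $\Gamma$ have no irreducible summand in common. Our first result is:

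\begin{theorem}\label{main}
Let $K$ be $\Gamma$-rigid, and let $T\subset T^m$ be a $\Gamma$-invariant subtorus, possibly trivial, which acts freely on $Z_K$. Then for all large $k$, the manifold $Z_K^k/T$ admits a $U(k+1)^m$-invariant Einstein metric of positive scalar curvature.
\end{theorem}

Regular polygons are rigid, and they give Einstein metrics on highly connected sums of arbitrarily many products of spheres (Example \ref{polygon}). Highly connected Einstein manifolds were previously obtained from actions of cohomogeneity at most one, as in \cite{B}, and from links of singularities, as in \cite{BGK}. The manifolds in Theorem \ref{main} are much more varied.

\begin{theorem}\label{universal}
Every finite simplicial complex $N$ is a full subcomplex of a $\Z/p$-rigid complex for some prime $p$. Moreover, for all large $k$ there is a $(4k+2)$-connected moment-angle manifold which admits an Einstein metric of positive scalar curvature and has an iterated suspension of $|N|$ as a homotopy retract.
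\end{theorem}

We turn to solitons. It is a long-standing question whether every closed shrinking Ricci soliton is locally a product of Einstein manifolds and K\"ahler-Ricci solitons; see \cite{C}, and \cite{DHW} for a numerical search. The simplest partial quotient gives a negative answer. We know of no earlier counterexample.

\begin{theorem}\label{main soliton}
Let $\delta>0$. If $k_1,k_2$ are sufficiently large and $\delta\le k_1/k_2\le1-\delta$, then $\C P^{k_1+k_2+1}$ admits a $U(k_1+1)\times U(k_2+1)$-invariant shrinking Ricci soliton which has positive sectional curvature and is neither Einstein nor K\"ahler. In particular, $\C P^N$ admits such a soliton for all large $N$.
\end{theorem}

The closest earlier results concern the Fubini-Study metric, which has infinitesimal solitonic deformations but is isolated among solitons \cite{K,LZ}.

The proofs rest on one observation: for large $k$, the metric induced on an intersection of quadrics solves \eqref{soliton} up to a relative error of order $1/k$, and the leading part of the linearized equation is a first order operator on the orbit polytope. Using the inverse of the dimension as a small parameter is an idea familiar from general relativity \cite{EST}, and spheres of large dimension also appear in \cite[Section 6]{P}. Our argument gives no explicit bound for $k$, and it leaves Question \ref{question} open for a general polytope.

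Section \ref{system} develops the analysis on a polytope, and Section \ref{metric} reduces \eqref{soliton} to it. Theorems \ref{main} and \ref{universal} are proved in Section \ref{proof}, and Theorem \ref{main soliton} in Section \ref{quotient}.

\section{Degenerate elliptic system}\label{system}

This section solves a nonlinear system on a polytope whose second order part has a small coefficient. The method is an energy estimate for high derivatives, in the spirit of Kohn and Nirenberg \cite{KN}.

Fix a simple $n$-polytope $P\subset\R^n$ with $m$ facets. Given $o\in\Int P$ and $\kappa_1,\ldots,\kappa_m>0$, let $\ell_j(x)=\kappa_j+a_j\cdot(x-o)$ be the affine function which vanishes on the $j$-th facet. We call $(o,\kappa)$ the \emph{parameter} and let it range over a compact set. All coefficients below are smooth in $x\in P$ and in the parameter. The letters $c,C$ denote positive constants independent of the parameter and of $\e\in(0,1]$. Put
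\[
E=(x-o)\cdot\partial,\qquad S=\sum_j\frac{a_j\otimes a_j}{\ell_j},\qquad w=\prod_j\ell_j,\qquad q=\sum_j\frac{\kappa_j}{\ell_j}.
\]
Then $E\ell_j=\ell_j-\kappa_j$, and
\begin{equation}\label{basic}
c\le S\le Cq,\qquad S^{-1}(a_j,a_j)\le\ell_j,\qquad Ew=(m-q)w.
\end{equation}
Moreover, $S^{-1}$ and $S^{-1}a_j/\ell_j$ extend smoothly over $P$. Indeed, near a boundary point, take the $\ell_j$ which vanish there as the first affine coordinates, and let $J$ be the diagonal matrix whose entries are these $\ell_j$ followed by $1$'s. Then $JS$ is smooth, it is block triangular and invertible at the point, and $S^{-1}=(JS)^{-1}J$.

Let $V$ be a Euclidean space. For smooth functions $P\to V$, put
\[
(f,v)=\int_Pw\langle f,v\rangle\,dx,\qquad[v]_0^2=(qv,v),\qquad[v]_1^2=\int_Pw\,S^{-1}(\partial v,\partial v)\,dx.
\]
We use three norms, in which the sums run over $|\mu|\le r$:
\begin{gather*}
\|v\|_r=\sum([\partial^\mu v]_0+[\partial^\mu v]_1),\qquad|f|_r=\sum(q^{-1}\partial^\mu f,\partial^\mu f)^{1/2},\\
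\|f\|_r^*=\sum\sup\{(\partial^\mu f,\phi)\mid[\phi]_0+\sqrt\e[\phi]_1\le1\}.
\end{gather*}
By the Cauchy-Schwarz inequality and \eqref{basic}, we have $\|f\|_r^*\le|f|_r$ and $|v|_{r+1}\le C\|v\|_r$. Put $s_0=m+n+1$. From now on $r\ge2s_0$, and constants may depend on $r$.

\begin{lemma}\label{Sobolev}
We have $\|f\|_{C^i}\le C|f|_{i+s_0}$. For a smooth function $F$, the map $f\mapsto F(x,f)$ is bounded and Lipschitz on bounded sets with respect to $|\cdot|_r$.
\end{lemma}

\begin{proof}
Fix a closed ball $D\subset\Int P$. Expand $f(x)$ by Taylor's formula at $z\in D$, and average over $z$. This gives
\[
|f(x)|\le C|f|_{s_0}+C\int_0^1t^{s_0-1}\int_D|\partial^{s_0}f((1-t)x+tz)|\,dz\,dt.
\]
On the ball $(1-t)x+tD$ we have $w/q\ge ct^{m+1}$, so the inner integral is at most $Ct^{-s_0/2}|f|_{s_0}$. This proves the first statement. In a product of derivatives of total order at most $r$, all factors but one have order at most $r/2\le r-s_0$ and so are bounded. Thus the second statement follows from the chain rule.
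\end{proof}

For a symmetric matrix $A$, write $A\cdot\partial^2=\sum A^{il}\partial_i\partial_l$.

\begin{lemma}\label{second order}
Suppose that $\pm A\le\delta S^{-1}$ and $|A|_r\le\delta$. Then
\begin{equation}\label{parts}
\Bigl|(A\cdot\partial^2u,\phi)+\int_Pw\,A(\partial u,\partial\phi)\,dx\Bigr|\le C\delta[u]_1[\phi]_0,
\end{equation}
and $\|A\cdot\partial^2v\|_r^*\le C\delta\e^{-1/2}\|v\|_r$.
\end{lemma}

\begin{proof}
Integrate by parts, noting that $w=0$ on $\partial P$. The error is the pairing of $\phi$ with $(\operatorname{div}A)\cdot\partial u+A(\partial\log w,\partial u)$. By \eqref{basic}, this function is bounded by $C\delta q^{1/2}S^{-1}(\partial u,\partial u)^{1/2}$, which gives \eqref{parts}. Next, $\partial^\mu(A\cdot\partial^2v)-A\cdot\partial^2\partial^\mu v$ is a sum of products $\partial^iA\,\partial^lv$ with $1\le i\le r$ and $i+l\le r+2$. By Lemma \ref{Sobolev}, its norm $|\cdot|_0$ is at most $C\delta|v|_{r+1}$. Now apply \eqref{parts} to $u=\partial^\mu v$.
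\end{proof}

Let a finite group $\Gamma$ act linearly on $V$ and affinely on $P$, fixing $o$. We consider $\Gamma$-equivariant operators
\[
L_0v=Ev+Bv+Hv,\qquad L_\e=L_0-2\e S^{-1}\cdot\partial^2+\e L_1.
\]
Here $B$ is a smooth matrix function, $Hv$ is a smooth function depending linearly on $(v(o),\partial v(o))$, and $L_1$ is a first order differential operator. The next lemma will be used to study the kernel of $L_0$.

\begin{lemma}\label{leading}
Let $v\ne0$ be a $C^i$ solution of $(E+B)v=0$, where $i>\sup|B|$. Then the Taylor polynomial of $v$ at $o$ of degree $i$ is nonzero. If its first nonzero homogeneous term $v_l$ has degree $l$, then $(l+B(o))v_l=0$.
\end{lemma}

\begin{proof}
Gronwall's inequality gives $|v(o+t(x-o))|\ge t^{\sup|B|}|v(x)|$ for $0<t\le1$, which proves the first statement. The second is the degree $l$ part of the equation.
\end{proof}

In the rest of this section we assume the following.

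\begin{assumption}\label{assumption}
There is $i\ge1$ such that, for every parameter, $L_0$ is injective on $\Gamma$-equivariant functions of class $C^i$.
\end{assumption}

\begin{proposition}\label{estimate}
Let $r$ be large. Then for all small $\e$ and all smooth equivariant $v$,
\[
N_\e(v):=\sum_{|\mu|\le r}([\partial^\mu v]_0+\sqrt\e[\partial^\mu v]_1)\le C\|L_\e v\|_r^*.
\]
In particular, $\|v\|_r\le C\e^{-1/2}\|L_\e v\|_r^*$.
\end{proposition}

\begin{proof}
Take $r\ge\sup|B|+(m+n)/2$ and $r>i+s_0$. For $|\mu|\le r$ and $u=\partial^\mu v$, we have
\[
\partial^\mu L_\e v=(E+|\mu|+B)u-2\e S^{-1}\cdot\partial^2u+f_\mu,\qquad|f_\mu|_0\le C|v|_{r-1}+C\e\|v\|_r.
\]
We pair this with $u$. By \eqref{basic},
\[
(Eu,u)=\tfrac12[u]_0^2-\tfrac{m+n}2(u,u).
\]
The term $((|\mu|+B-\frac{m+n}2)u,u)$ is nonnegative if $|\mu|=r$, and is at least $-C|v|_{r-1}[u]_0$ if $|\mu|<r$. So by \eqref{parts},
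\[
\tfrac12[u]_0^2+2\e[u]_1^2\le C\bigl(\|L_\e v\|_r^*+|v|_{r-1}+\e\|v\|_r\bigr)\bigl([u]_0+\sqrt\e[u]_1\bigr).
\]
Since $\e\|v\|_r\le\sqrt\e N_\e(v)$, summing over $\mu$ gives, for small $\e$,
\begin{equation}\label{Garding}
N_\e(v)\le C(\|L_\e v\|_r^*+|v|_{r-1}).
\end{equation}

If the proposition fails, then there are a convergent sequence of parameters, a sequence $\e\to0$, and equivariant functions $v_\e$ with $N_\e(v_\e)=1$ and $\|L_\e v_\e\|_r^*\to0$. The set $\{q\ge R\}$ contributes at most $1/R$ to $|v_\e|_{r-1}$. So by Rellich's theorem, a subsequence converges in $|\cdot|_{r-1}$, and hence in $C^i$. The limit $v$ is nonzero by \eqref{Garding}. Testing against functions supported in $\Int P$ shows $L_0v=0$, contrary to Assumption \ref{assumption}.
\end{proof}

Now we consider an equivariant equation
\begin{equation}\label{nonlinear}
L_\e v=f+\e F(x,v,\partial v,v(o),\e)+\e^2A(x,v,\e)\cdot\partial^2v.
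\end{equation}
Here $f$ is independent of $\e$, and $F,A$ are smooth, up to $\e=0$, wherever $|\e v|$ is small. We require that for bounded $v$, the matrices $A$ and $\partial_vA$ lie between $\pm CS^{-1}$.

\begin{theorem}\label{existence}
Let $r$ be large and then $\e$ be small. If $L_\e$ is Fredholm of index zero on smooth equivariant functions, then \eqref{nonlinear} has an equivariant solution $v\in C^3$ with $\|v\|_{C^3}+\|v\|_r\le C$. For fixed $\e$, this solution depends continuously in $C^3$ on the parameter, on the set where the index condition holds.
\end{theorem}

\begin{proof}
By Proposition \ref{estimate}, $L_\e$ is bijective on smooth equivariant functions. Put $v_0=L_\e^{-1}f$. The same proposition for $r+1$ gives $\|v_0\|_r\le C$, because $[u]_1\le C[\partial u]_0$. Let $Q(v)$ be the sum of the last two terms of \eqref{nonlinear}. By Lemmas \ref{Sobolev} and \ref{second order}, on the ball $\|v-v_0\|_r\le1$ we have
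\[
\|Q(v)\|_r^*\le C\e,\qquad\|Q(v)-Q(v')\|_r^*\le C\e\|v-v'\|_r.
\]
So for small $\e$, the map $v\mapsto v_0+L_\e^{-1}Q(v)$ preserves the smooth equivariant functions in this ball and has Lipschitz constant at most $C\sqrt\e\le1/2$. The iterates of $v_0$ converge in $\|\cdot\|_r$, hence in $C^3$, to a solution. Applying Proposition \ref{estimate} to differences, we see by induction that each iterate is continuous in the parameter. The convergence is uniform, so the limit is continuous too.
\end{proof}

\section{Invariant metric}\label{metric}

This section writes the soliton equation on a partial quotient in the form \eqref{nonlinear}. We keep the notation above. For positive integers $k_1,\ldots,k_m$, let
\[
Z=\Bigl\{z\in\prod_j\C^{k_j+1}\Bigm|\text{there is $x\in P$ with $|z_j|^2=\ell_j(x)$ for all $j$}\Bigr\}.
\]
Since $P$ is simple, $Z$ is a closed manifold, and $x$ is a smooth map on it. If all $k_j$ equal $k$ and $K$ is the boundary of the dual of $P$, then $Z$ is the standard smooth model of $Z_K^k$ \cite{BP,GL}. Let $T\subset T^m$ be a subtorus acting freely on $Z$, put $M=Z/T$, and let $g_0$ be the quotient of the metric induced on $Z$. The group $G$ generated by $\prod U(k_j+1)$ and complex conjugation acts isometrically on $M$ with orbit space $P$. Throughout, ``invariant'' means $G$-invariant.

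Let $\s$ be the Lie algebra of $T^m/T$, and let $\xi_j\in\s$ be the images of the standard basis vectors. Over $\Int P$, the manifold $M$ is the product of $\Int P$ and a principal $T^m/T$-bundle over $\prod\C P^{k_j}$. The natural connection $\theta$ of this bundle has curvature $2\sum\omega_j\xi_j$, where $\omega_j$ is the K\"ahler form of the Fubini-Study metric $g_j$ with Ricci tensor $(2k_j+2)g_j$. The point with $z_j=(\sqrt{\ell_j},0,\ldots,0)$ is fixed by $\prod U(k_j)$ and by conjugation. Hence over $\Int P$, an invariant vector field is a vector field on $\Int P$, and an invariant symmetric $2$-tensor has the form
\begin{equation}\label{form}
\gamma+h(\theta,\theta)+\sum_jF_jg_j,
\end{equation}
where $\gamma$ is a symmetric $2$-tensor, $h$ is a $\Sym^2\s^*$-valued function, and the $F_j$ are functions on $\Int P$. For $g_0$, these components are
\[
\gamma_0=S/4,\qquad h_0=\Bigl(\sum_j\xi_j\otimes\xi_j/\ell_j\Bigr)^{-1},\qquad F_j=\ell_j.
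\]

Put $V=\R^m\oplus\Sym^2(\R^n)^*\oplus\Sym^2\s$. For $u=(\alpha,\beta,\beta')\colon P\to V$, let $g_u$ be the tensor \eqref{form} with
\[
\gamma=\sum_j\alpha_j\frac{d\ell_j^2}{4\ell_j}+\beta,\qquad h=h_0\Bigl(\sum_j\alpha_j\frac{\xi_j\otimes\xi_j}{\ell_j}+\beta'\Bigr)h_0,\qquad F_j=\alpha_j\ell_j.
\]
We call $u$ the \emph{coefficient vector} of $g_u$. That of the metric $g_0$ is $u_*=((1,\ldots,1),0,0)$.

\begin{lemma}\label{Whitney}
The map $u\mapsto g_u$ is a bijection from $C^\infty(P,V)$ to the smooth invariant symmetric $2$-tensors on $M$. It takes smooth families to smooth families in both directions.
\end{lemma}

\begin{proof}
The tensor multiplying $\alpha_j$ is $|dz_j|^2$ restricted to the orthogonal complement of the $T$-orbits. Those multiplying $\beta$ and $\beta'$ are products of the $dx_i$, and products of the $g_0$-duals of the Killing fields in $\s$. So $g_u$ is smooth on $M$ if $u$ is smooth.

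Conversely, let $g$ be a smooth invariant tensor. It determines $u$ on $\Int P$. Take a point of $P$, and let $I$ be the set of facets through it. The points with $z_j=(r_j,0,\ldots,0)$, where $r_j\in\R$ and $r_j>0$ for $j\notin I$, form a submanifold $\Sigma$. Local coordinates on $\Sigma$ are the $r_j$ for $j\in I$, together with $n-|I|$ affine functions $x'$ of $x$. The sign changes of the $r_j$ belong to $G$. By Whitney's theorem \cite{W}, a smooth function even in these $r_j$ is a smooth function of the $r_j^2=\ell_j$ and $x'$, also in families.

The value of $g$ on the second coordinate vector of $\C^{k_j+1}$ is an even smooth function on $\Sigma$, and it equals $\alpha_j$. So $\alpha$ is smooth, and by subtraction we may assume $\alpha=0$. Then $g$ annihilates that coordinate vector. Where $r_j=0$, it therefore annihilates all of $\C^{k_j+1}$, by $U(k_j+1)$-invariance. Consider the matrix of $g|_\Sigma$ in the coordinates $r_j,x'$. An entry with exactly one index $j$ is odd in $r_j$, the others are even in $r_j$, and the $(j,j)$-entry vanishes at $r_j=0$. So $g|_\Sigma$ is a combination of products of $r_jdr_j$ and $dx'$ with even coefficients, and $\beta$ is smooth. Finally, the $\xi_j$ for $j\in I$ are independent since $T$ acts freely. Complete them to a basis of $\s$ by vectors $\xi'$. The fields $\xi_j/r_j$ and $\xi'$ are smooth and independent along $\Sigma$. The same parity argument, applied to the $g_0$-dual of $g$ in this frame, shows that $\beta'$ is smooth.
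\end{proof}

If $u$ is uniformly close to $u_*$, then $g=g_u$ is a metric for all $k_j$. Put $\sigma=\frac12\log\det h+\sum k_j\log F_j$, so that $\Delta_g=\Delta_\gamma+\nabla\sigma\cdot\nabla$ on invariant functions. By the standard formulas for torus bundles \cite{WZ} and Riemannian submersions, the components of $\Ric(g)$ in the sense of \eqref{form} are
\begin{equation}\label{Ricci}
\begin{aligned}
&\Ric(\gamma)-\Hess\sigma-\tfrac14\tr(h^{-1}dh\,h^{-1}dh)-\tfrac12\sum k_j(d\log F_j)^2,\\
&\sum2k_j(h\xi_j)^2/F_j^2-\tfrac12(\Delta_gh-\nabla h\cdot h^{-1}\nabla h),\\
&2k_j+2-\rho_j-\tfrac12\nabla\sigma\cdot\nabla F_j,
\end{aligned}
\end{equation}
where
\begin{equation}\label{rho}
\rho_j=\rho_j(g)=\frac{2h(\xi_j,\xi_j)}{F_j}+\frac12F_j\Delta_\gamma\log F_j.
\end{equation}

We fix the gauge by DeTurck's method \cite{D}. Let $\nabla^0$ be the connection of $g_0$, and put $W=\tr_g(\nabla^g-\nabla^0)$. Then $\Delta_g\phi+W\phi=\tr_g\Hess_{g_0}\phi$ for every function $\phi$. Evaluating this on invariant functions, we get
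\begin{equation}\label{drift}
\nabla\sigma+W=\sum_j\frac{k_j}{F_j}\nabla^0\ell_j+W',
\end{equation}
where $W'$ is a function of $(x,u,\partial u)$ over $\Int P$ which is independent of the $k_j$.

Now suppose that $2k_j=\lambda\kappa_j$ for all $j$, and put $\e=1/\lambda$. Define
\[
U=-\frac12\nabla^0\sum_j\ell_j,\qquad Y_j=\frac{\kappa_j\nabla^0\ell_j}{2\ell_j}=\frac{2\kappa_jS^{-1}a_j}{\ell_j}.
\]
The identity $\sum\kappa_ja_j/\ell_j=\sum a_j-S(x-o)$ gives $U+\sum Y_j=-2E$. So \eqref{drift} becomes
\begin{equation}\label{Y}
\nabla\sigma+W+\lambda U=\lambda Y+W',\qquad Y=-2E+\sum_j(\alpha_j^{-1}-1)Y_j.
\end{equation}
Let $\Phi(u)$ be the coefficient vector of
\[
\Ric(g_u)-\tfrac12\Lie_{W+\lambda U}g_u-\lambda g_u.
\]

\begin{lemma}\label{structure}
We have
\[
\Phi(u)=\lambda\T(x,u,\partial u)-\tfrac12\gamma^{-1}\cdot\partial^2u+\mathcal R(x,u,\partial u),
\]
where $\T$, $\mathcal R$ and $\gamma^{-1}$ are independent of $\lambda$ and are smooth for $x\in P$ and $u$ near $u_*$. Over $\Int P$, the components of the tensor $g_{\T}$ are
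\begin{equation}\label{transport}
\begin{aligned}
&-\tfrac12\Lie_Y\gamma-\tfrac14\sum\kappa_j(d\log F_j)^2-\gamma,\\
&\sum\kappa_j(h\xi_j)^2/F_j^2-\tfrac12Yh-h,\\
&\kappa_j-\tfrac12YF_j-F_j.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
First let the $k_j$ be arbitrary. The tensor $\Ric(g)-\frac12\Lie_Wg$ is the sum of $-\frac12\tr_g\nabla^0\nabla^0g$ and a smooth function of $(g,\nabla^0g)$. Substitute $g=g_u$, which is a combination of fixed smooth tensors with coefficients $u$. The second derivatives of $u$ contribute the tensor with coefficient vector $-\frac12\gamma^{-1}\cdot\partial^2u$, where $\gamma^{-1}=(g^{-1}(dx_i,dx_l))$. The rest is a family of smooth invariant tensors depending smoothly on the values of $u$ and $\partial u$. By Lemma \ref{Whitney}, its coefficient vector $\Psi(x,u,\partial u)$ is smooth for $x\in P$, and so is $\gamma^{-1}$.

By \eqref{Ricci} and \eqref{drift}, we have $\Psi=\Psi_0+\sum k_j\Psi_j$ over $\Int P$, with $\Psi_0,\ldots,\Psi_m$ independent of the $k_j$. Comparing different values of the $k_j$ shows that each of them is smooth on $P$. The field $U$ is smooth on $M$, so the coefficient vector of $\Lie_Ug_u$ is also a smooth function of $(x,u,\partial u)$, independent of the $k_j$. Setting $2k_j=\lambda\kappa_j$ gives the first statement, and \eqref{transport} follows from \eqref{Ricci} and \eqref{Y}.
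\end{proof}

Define a projection $\Pi$ of $\R^m$ by $(\Pi\eta)_j=\kappa_j^{-1}S(o)^{-1}(a_j,\sum_i\eta_ia_i)$. Then
\[
\Img\Pi=\{(a_j\cdot y/\kappa_j)_j\mid y\in\R^n\},\qquad\Ker\Pi=\{\eta\mid\textstyle\sum\eta_ja_j=0\}.
\]
For $v\colon P\to V$, we always denote its $\R^m$-component by $\eta$.

\begin{lemma}\label{linearization}
We have $\T(x,u_*,0)=0$, and the linearization of $\T$ at $u_*$ has the form $E+B$ for a smooth matrix function $B$ on $P$. If $v\ne0$ is a $C^i$ solution of $(E+B)v=0$ with $i>\sup|B|$, then one of the following holds:
\begin{enumerate}
\item $\eta(o)$ is a nonzero element of $\Img\Pi$;
\item $\eta(o)=0$, and $\partial\eta(o)$ is a nonzero linear map $\R^n\to\Ker\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $u_*$ we have $Y=-2E$. The equation $E\ell_j=\ell_j-\kappa_j$ gives
\[
\Lie_E\gamma_0=\gamma_0+\tfrac14\sum\kappa_j(d\log\ell_j)^2,\qquad Eh_0=h_0-\sum\kappa_j(h_0\xi_j)^2/\ell_j^2,
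\]
so \eqref{transport} vanishes at $u_*$.

The variation of $Y$ is $-\sum\eta_jY_j$. In the variation of \eqref{transport}, derivatives of $v$ other than $Ev$ occur only in the first line, through
\[
\sum d\eta_j\cdot\gamma_0(Y_j,\,\cdot\,)-\tfrac12\sum\kappa_j\,d\eta_j\cdot d\log\ell_j.
\]
This is zero by the definition of $Y_j$. So the linearization is $E+B$, and $B$ is smooth on $P$ by Lemma \ref{structure}. The variation of the last line of \eqref{transport} is
\begin{equation}\label{eta}
(E-1)(\ell_j\eta_j)+\tfrac12\sum_i\eta_iY_i\ell_j.
\end{equation}
Hence the $\R^m$-component of $B(o)v$ is $(\Pi-1)\eta$. If $\eta=0$, then the variation of the first line is $\Lie_E\beta-\beta=E\beta+\beta$. Since $\sum\kappa_j\xi_j\otimes\xi_j/\ell_j^2=h_0^{-1}$ at $o$, the zeroth order part of the variation of the second line at $o$ is $2\,\delta h-\delta h$. Thus $B(o)$ is the identity on the subspace $\{\eta=0\}$. It follows that $l+B(o)$ is invertible for $l\ge2$, and that the $\R^m$-component embeds its kernel in $\Img\Pi$ for $l=0$ and in $\Ker\Pi$ for $l=1$. Now Lemma \ref{leading} completes the proof.
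\end{proof}

\begin{proposition}\label{reduction}
The equation $\Phi(u_*+\e v)=0$ has the form \eqref{nonlinear} with $L_0=E+B$. If $\Gamma$ permutes the $\ell_j$ and preserves $T$, then the equation is $\Gamma$-equivariant, and $L_\e$ is Fredholm of index zero on smooth equivariant functions.
\end{proposition}

\begin{proof}
Let $L_\e$ be $\e$ times the linearization of $\Phi$ at $u_*$. Lemmas \ref{structure} and \ref{linearization} and Taylor's formula give \eqref{nonlinear}, with $f=-\mathcal R(x,u_*,0)$ and $A=(\gamma^{-1}-\gamma_0^{-1})/2\e$. The bounds on $A$ hold because $\gamma-\gamma_0$ is linear in $\e v$ and lies between $\pm C\e|v|S$. By Lemma \ref{Whitney}, $L_\e$ is the restriction to $(G\rtimes\Gamma)$-invariant tensors of an invariant operator on $M$ with the same principal symbol as $\frac\e2\nabla^{0*}\nabla^0$. So it has index zero.
\end{proof}

\section{Proof of Theorem \ref{main} and its applications}\label{proof}

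This section proves Theorems \ref{main} and \ref{universal}. We use Perelman's theorem that a closed shrinking Ricci soliton satisfies $\Ric+\Hess\phi=\lambda g$ for a smooth function $\phi$; see \cite{P,ELM}. After adding a constant to $\phi$, one has the standard identity
\begin{equation}\label{potential}
\Delta\phi-|\nabla\phi|^2+2\lambda\phi=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P=\{x\mid1+a_j\cdot x\ge0\text{ for all }j\}$, $o=0$, $\kappa_j=1$ and $k_j=k$. Then $\lambda=2k$ and $U=0$. Since $(1,\ldots,1)\in\Ker\Pi$, rigidity implies that $\R^n\cong\Img\Pi$ has no nonzero $\Gamma$-invariant vector. It also says that there is no nonzero equivariant linear map $\R^n\to\Ker\Pi$. So Assumption \ref{assumption} holds by Lemma \ref{linearization}. By Theorem \ref{existence} and Proposition \ref{reduction}, for large $r$ and $k$ we get a $(G\rtimes\Gamma)$-invariant metric $g=g_{u_*+\e v}$ with $\|v\|_r\le C$ and
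\[
\Ric(g)-\tfrac12\Lie_Wg=\lambda g.
\]
This is an elliptic system on $M$, so $g$ is smooth.

It remains to show that the potential $\phi$ vanishes. By averaging, we may take it $(G\rtimes\Gamma)$-invariant. Then $W+\nabla\phi$ is an invariant Killing field, so it is a vector field on $\Int P$ annihilating every $F_j$. The forms $dF_j=a_j+O(\e)$ span, so $W=-\nabla\phi$. Thus \eqref{potential} reads $\tr_g\Hess_{g_0}\phi+2\lambda\phi=0$, that is,
\[
\gamma^{-1}\cdot\partial^2\phi+\lambda Y\phi+b(x,u)\cdot\partial\phi+2\lambda\phi=0.
\]
Here $b=\tr_g\Hess_{g_0}x-\lambda Y$ is independent of $\lambda$, and it is smooth on $P$ because both of its terms are. Multiplying by $-\e/2$ and using \eqref{Y}, we get
\[
(E-1-2\e S^{-1}\cdot\partial^2)\phi=\e\,b'(x,v,\e)\cdot\partial\phi+\e^2A\cdot\partial^2\phi
\]
with $b'$ smooth. There is no nonzero invariant linear function, so $E-1$ satisfies Assumption \ref{assumption} by Lemma \ref{leading}. Then Proposition \ref{estimate} and Lemmas \ref{Sobolev} and \ref{second order} give $\|\phi\|_r\le C\sqrt\e\|\phi\|_r$. Therefore $\phi=0$ for large $k$, and $g$ is Einstein.
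\end{proof}

The real regular representation of a cyclic group contains each irreducible representation once. So $K$ is $\Z/m$-rigid whenever $\Z/m$ permutes its $m$ vertices cyclically.

\begin{example}\label{polygon}
Let $K$ be the boundary of a regular $m$-gon with $m\ge4$, and put $d=2k+1$. Gitler and L\'opez de Medrano \cite{GL} proved that $Z_K^k$ is diffeomorphic to a connected sum of products of two spheres. The summands can be read off from homology, and Theorem \ref{main} shows that
\[
\mathop{\#}_{j=2}^{m-2}\bigl(S^{jd+1}\times S^{(m-j)d+1}\bigr)^{\#(j-1)\binom{m-2}{j}}
\]
is Einstein for all large odd $d$. For $m=5$, this is the sum of five copies of $S^{2d+1}\times S^{3d+1}$.
\end{example}

We obtain more rigid complexes from trigonometric curves. For a nonempty finite set $\mathcal A$ of positive integers, put
\[
a(t)=(e^{ist})_{s\in\mathcal A}\in\C^{\mathcal A}=\R^n.
\]
Let $\mathcal Q$ be the convex hull of this curve, and let $\mathcal Q_p$ be the convex hull of the points $a(2\pi j/p)$ for $j\in\Z/p$.

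\begin{lemma}\label{Chebotarev}
If $p>2\max\mathcal A$ is prime, then $\mathcal Q_p$ is a simplicial $n$-polytope with $p$ vertices, and its boundary is $\Z/p$-rigid.
\end{lemma}

\begin{proof}
Chebotarev's theorem \cite{SL} states that every minor of the matrix $(e^{2\pi ijl/p})_{j,l\in\Z/p}$ is nonzero. Applied to the rows $0$ and $\pm s$ for $s\in\mathcal A$, it shows that any $n+1$ of the points are affinely independent. The points lie on a sphere, sum to zero, and are permuted cyclically by a rotation. So the lemma follows.
\end{proof}

The next lemma is the classical Riesz product argument.

\begin{lemma}\label{Riesz}
Let $D\ge2$ be an integer. If every element of $\mathcal A$ exceeds $D$ times the sum of the smaller elements, then $\mathcal Q$ contains the polydisc of radius $1-1/D$.
\end{lemma}

\begin{proof}
Let $f(t)=\sum_{|l|<D}(1-|l|/D)e^{ilt}\ge0$ be the Fej\'er kernel. There is no nontrivial relation $\sum l_ss=0$ with integers $|l_s|\le D$. So for any real numbers $t_s$, the product $\prod_sf(st-t_s)\,dt/2\pi$ is a probability measure, and the mean of $a(t)$ with respect to it is $(1-1/D)(e^{it_s})_s$. The convex hull of these means is the polydisc.
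\end{proof}

Now we can prove the second theorem.

\begin{proof}[Proof of Theorem \ref{universal}]
Assign distinct primes $b_v$ to the vertices $v$ of $N$. Put $t_v=2\pi/b_v$, $b=\prod_vb_v$, and $b_\sigma=\prod_{v\in\sigma}b_v$. Let $R$ be the set of residues $l\in\Z/b$ such that $\gcd(l,b)=b_\sigma$ for some simplex $\sigma\in N$, possibly empty. For such $l$, the number $e^{ilt_v}$ is $1$ if $v\in\sigma$ and has order $b_v$ otherwise. So it is not constant on any non-simplex $\tau$ of $N$. Hence there is $D\ge2$ such that
\begin{equation}\label{mean}
\Bigl|\frac1{|\tau|}\sum_{v\in\tau}e^{ilt_v}\Bigr|<1-\frac1D\qquad\text{for all $l\in R$ and $\tau\notin N$.}
\end{equation}
By Dirichlet's theorem, the class $l$ contains infinitely many prime multiples of $\gcd(l,b)$. Choose two of them for each $l\in R$, so that the set $\mathcal A$ of all chosen integers satisfies the hypothesis of Lemma \ref{Riesz}. For a large prime $p$, let $t_v'$ be a multiple of $2\pi/p$ nearest to $t_v$. We claim that the full subcomplex of $\partial\mathcal Q_p$ on the vertices $a(t_v')$ is $N$.

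Let $\tau\notin N$. By \eqref{mean} and Lemma \ref{Riesz}, the barycenter of the $a(t_v)$ for $v\in\tau$ is interior to $\mathcal Q$. Since $\mathcal Q_p$ converges to $\mathcal Q$, the barycenter of the $a(t_v')$ is interior to $\mathcal Q_p$ for large $p$. So these vertices do not span a face.

Let $\sigma\in N$ be nonempty. Let $\Theta\subset\R/2\pi\Z$ be the subgroup of order $b_\sigma$, which contains $t_v$ for $v\in\sigma$. Let $\mathcal F$ be the space of real affine functions of $a(t)$. Every residue modulo $b_\sigma$ lifts to an element of $R$ congruent to $1$ modulo $b/b_\sigma$. So every character of $\Theta$ is the restriction of $e^{ist}$ for two distinct $s\in\mathcal A$, and therefore
\[
\mathcal F\to\R^\Theta\oplus\R^\Theta,\qquad f\mapsto(f|_\Theta,f'|_\Theta)
\]
is surjective. The two integers $s,s'$ chosen for the residue $b_\sigma$ have greatest common divisor $b_\sigma$. So $f_0=2-\cos st-\cos s't\in\mathcal F$ is nonnegative and vanishes exactly on $\Theta$, where $f_0''>0$. Replace $t_v\in\Theta$ by $t_v'$ for $v\in\sigma$ to get a set $\Theta'$. By surjectivity, there is $f\in\mathcal F$ with $f=f'=0$ on $\Theta'$, and $f\to f_0$ as $p\to\infty$. Then $f\ge0$ for large $p$. So the $a(t_v')$ for $v\in\sigma$ lie on a proper face of $\mathcal Q_p$, which is a simplex. This proves the claim, and the first statement follows from Lemma \ref{Chebotarev}.

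For the second statement, let $N'$ be the union of the cone on $N$ and the full simplex on the vertices of $N$. Take a rigid $K$ containing $N'$ as a full subcomplex. Then $Z_K^k$ is Einstein for large $k$ by Theorem \ref{main}. It is $(4k+2)$-connected, being homotopy equivalent to the complement of linear subspaces of codimension at least $4k+4$. Coordinate projection retracts it onto
\[
Z_{N'}^k\simeq Z_N^k*S^{2k+1}\simeq\Sigma^{2k+2}Z_N^k.
\]
By \cite{BBCG1}, $\Sigma Z_N^k$ is homotopy equivalent to the wedge of the spaces $\Sigma^{2+(2k+1)|I|}|N_I|$ over the nonempty full subcomplexes $N_I$ of $N$. Taking $N_I=N$ finishes the proof.
\end{proof}

\section{Complex projective space}\label{quotient}

This section proves Theorem \ref{main soliton}. Here $\Gamma$ is trivial, so both cases of Lemma \ref{linearization} have to be dealt with. We will absorb the first into the soliton vector field and remove the second by moving the point $o$.

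Let $P=[-1,1]$, $\lambda=2k_1$, $\kappa_1=1$ and $\kappa_2=R=k_2/k_1$, and let $T$ be the diagonal circle of $T^2$. Then
\[
\ell_1=\frac{1+x}{2c_1},\qquad\ell_2=\frac{1-x}{2c_2},\qquad\text{where}\quad c_1=\frac{1+o}2,\quad c_2=\frac{1-o}{2R}.
\]
So $c_1\ell_1+c_2\ell_2=1$, the manifold $Z$ is the ellipsoid $c_1|z_1|^2+c_2|z_2|^2=1$, and $M=\C P^{k_1+k_2+1}$. We restrict the parameter to the compact set
\begin{equation}\label{range}
\frac1{1-\delta}\le R\le\frac1\delta,\qquad R^{-1/2}\le t:=\frac{1-o}{1+o}\le R^{1/2}.
\end{equation}
On this set, $c_2/c_1=t/R\le\sqrt{1-\delta}$.

The proof takes three steps. The first step is to solve a modified equation. For $v\colon P\to V$, put
\[
y=c_1\ell_1\eta_1+c_2\ell_2\eta_2,\qquad\tau(v)=\eta_1(o),\qquad\Lambda(v)=y'(o).
\]

\begin{lemma}\label{modified}
For small $\e$ there is $v$ with $\|v\|_{C^3}\le C$, depending continuously on $o$, such that $g=g_{u_*+\e v}$ and $X=W+\lambda U+\tau(v)\nabla^0x$ satisfy
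\begin{equation}\label{modified equation}
\Ric(g)-\tfrac12\Lie_Xg-\lambda g+\Lambda(v)(x-o)g_0=0.
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{reduction}, this equation has the form \eqref{nonlinear} with $L_0=E+B+H$, where $Hv$ is the coefficient vector of
\[
-\tfrac12\tau(v)\Lie_{\nabla^0x}g_0+\Lambda(v)(x-o)g_0.
\]
Indeed, the remaining term $-\frac\e2\tau(v)\Lie_{\nabla^0x}g_v$ can be included in $\e F$. Since $H$ has finite rank, $L_\e$ still has index zero. So by Theorem \ref{existence}, it suffices to verify Assumption \ref{assumption}.

Suppose that $L_0v=0$, where $v\in C^i$ and $i$ is large. By \eqref{eta}, for $j=1,2$,
\begin{equation}\label{homogeneous}
(E-1)(\ell_j\eta_j)+\tfrac12\bigl(\eta_1Y_1+\eta_2Y_2-\tau(v)\nabla^0x\bigr)\ell_j+\Lambda(v)(x-o)\ell_j=0.
\end{equation}
Multiply by $c_j$ and add. The vector field annihilates the constant $\sum c_j\ell_j$, so
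\[
(E-1)y+\Lambda(v)(x-o)=0.
\]
Evaluating this equation and its derivative at $o$ gives $y(o)=0$ and $y'(o)=\Lambda(v)=0$. Since $\Img\Pi=\{\eta\mid\sum c_j\kappa_j\eta_j=0\}$, we get $\eta(o)\in\Img\Pi$. Then \eqref{homogeneous} at $o$ reduces to $\tau(v)=0$, so $\eta(o)=0$. Together with $y'(o)=0$, this gives $\eta'(o)\in\Img\Pi$. Thus $(E+B)v=0$, and neither case of Lemma \ref{linearization} holds. Therefore $v=0$.
\end{proof}

The second step is to compute $\Lambda(v)$. Put $b(s)=s/(1+s)^2$.

\begin{lemma}\label{obstruction}
The solution in Lemma \ref{modified} satisfies
\[
\Lambda(v)=\frac{4(c_1-c_2)}{1-o^2}\bigl(b(t^2/R)-b(R)\bigr)+O(\e),
\]
uniformly on the set \eqref{range}.
\end{lemma}

\begin{proof}
By \eqref{Y}, we have $\nabla\sigma+X=-2\lambda E+X_1$, where $X_1$ is bounded in $C^1$ near $o$. Also $F_j=\ell_j+\e\ell_j\eta_j$, so $\lambda(\kappa_j+EF_j-F_j)=(E-1)(\ell_j\eta_j)$. Then by \eqref{Ricci}, the $g_j$-component of \eqref{modified equation} is
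\[
(E-1)(\ell_j\eta_j)+2-\rho_j(g)-\tfrac12X_1F_j+\Lambda(v)(x-o)\ell_j=0.
\]
Multiply by $c_j$, add, and differentiate at $o$. The derivative of $(E-1)y$ vanishes there, and $\sum c_jF_j=1+\e y$. Since $v$ is bounded in $C^3$, we obtain
\begin{equation}\label{Lambda}
\Lambda(v)=\bigl(c_1\rho_1(g_0)+c_2\rho_2(g_0)\bigr)'(o)+O(\e).
\end{equation}

We have $\xi_1=-\xi_2$ and $|\nabla^0\ell_j|^2=4a_j^2/S$. So by \eqref{rho},
\[
\rho_j(g_0)=2\pi_j-2p_j+\tfrac12\Delta_{\gamma_0}\ell_j,\qquad\text{where}\quad\pi_j=\frac{1/\ell_j}{1/\ell_1+1/\ell_2},\quad p_j=\frac{a_j^2}{\ell_jS}.
\]
Since $\pi_1+\pi_2=p_1+p_2=\sum c_j\ell_j=1$, this gives
\[
c_1\rho_1(g_0)+c_2\rho_2(g_0)=2(c_1-c_2)(\pi_1-p_1).
\]
The ratios $\pi_1/\pi_2=\ell_2/\ell_1$ and $p_1/p_2=(c_2/c_1)^2\ell_2/\ell_1$ both have logarithmic derivative $-2/(1-x^2)$, and at $o$ they equal $R$ and $t^2/R$. Hence
\[
\pi_1'(o)=-\frac{2b(R)}{1-o^2},\qquad p_1'(o)=-\frac{2b(t^2/R)}{1-o^2}.
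\]
Substituting these into \eqref{Lambda} completes the proof.
\end{proof}

The last step is to choose $o$ and to examine the resulting metric.

\begin{proof}[Proof of Theorem \ref{main soliton}]
At the two ends of the interval for $t$ in \eqref{range}, the number $t^2/R$ equals $R^{-2}$ and $1$. The function $b$ is strictly increasing on $(0,1]$, so
\[
b(R^{-2})<b(R^{-1})=b(R)<b(1),
\]
with gaps bounded below in terms of $\delta$. By Lemma \ref{obstruction}, for large $k_1$ the continuous function $o\mapsto\Lambda(v)$ changes sign. At a zero, \eqref{modified equation} is the soliton equation \eqref{soliton}. It is an elliptic system for $g$, so $g$ and $X$ are smooth.

By \eqref{drift}, $W=\sum k_j(\nabla^0\ell_j-\nabla F_j)/F_j+O(1)$ is bounded near $o$. On the other hand, $c_2/c_1\le\sqrt{1-\delta}$, so $U(o)$ is bounded away from zero. Hence $XF_1=\lambda U\ell_1+O(1)$ is nonzero at $o$. Thus $X$ is not a Killing field, and $g$ is not Einstein.

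Suppose that $g$ is K\"ahler for some complex structure. The K\"ahler form is harmonic, so it is invariant under $U(k_1+1)\times U(k_2+1)$. Identify $\s$ with $\R$ by $\xi_1$, so that $d\theta=2(\omega_1-\omega_2)$. By invariance under the isotropy group, the K\"ahler form over $\Int P$ is $\pm F_1\omega_1\pm F_2\omega_2+f(x)\,dx\wedge\theta$. It is closed, so $|F_1'|=|F_2'|$. This contradicts $F_1'/F_2'=-c_2/c_1+O(\e)$.

Finally, a point and two tangent vectors span at most three complex dimensions in each $\C^{k_j+1}$. So every tangent $2$-plane of $M$ can be moved by $G$ to be tangent to $\C P^5=P(\C^3\oplus\C^3)$. This submanifold is a component of the fixed set of an involution in $G$, and so it is totally geodesic. Its metric is $g_{u_*+\e v}$, formed with $k_1=k_2=2$. On this fixed manifold, that metric differs by $O(\e)$ in $C^2$ from the quotient of an ellipsoid by a free circle action. The quotient has positive sectional curvature by the formulas of Gauss and O'Neill, uniformly on the set \eqref{range}. Therefore $g$ has positive sectional curvature for small $\e$, and the proof is finished.
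\end{proof}

\begin{thebibliography}{99}
\bibitem{BBCG1} A. Bahri, M. Bendersky, F.R. Cohen and S. Gitler, The polyhedral product functor: a method of decomposition for moment-angle complexes, arrangements and related spaces, Adv. Math. \textbf{225} (2010).
\bibitem{BBCG2} A. Bahri, M. Bendersky, F.R. Cohen and S. Gitler, Operations on polyhedral products and a new topological construction of infinite families of toric manifolds, Homology Homotopy Appl. \textbf{17} (2015).
\bibitem{BaM} Ya.V. Bazaikin and I.V. Matvienko, On the moment-angle manifolds with positive Ricci curvature, arXiv:1011.5371.
\bibitem{B} C. B\"ohm, Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces, Invent. Math. \textbf{134} (1998).
\bibitem{BoM} F. Bosio and L. Meersseman, Real quadrics in $\C^n$, complex manifolds and convex polytopes, Acta Math. \textbf{197} (2006).
\bibitem{BGK} C.P. Boyer, K. Galicki and J. Koll\'ar, Einstein metrics on spheres, Ann. of Math. \textbf{162} (2005).
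\bibitem{BP} V.M. Buchstaber and T.E. Panov, \emph{Toric Topology}, Math. Surveys Monogr. \textbf{204}, Amer. Math. Soc., 2015.
\bibitem{C} H.-D. Cao, Geometry of Ricci solitons, Chinese Ann. Math. Ser. B \textbf{27} (2006).
\bibitem{CJ} S. Choi and H. Jang, Smooth structures on polyhedral products of disks and spheres, arXiv:2611.24814.
\bibitem{CS} A.C.-P. Chu and D. Stern, A variational construction for Einstein metrics on connected sums of $S^2\times S^2$, arXiv:2610.29882.
\bibitem{DHW} A.S. Dancer, S.J. Hall and M.Y. Wang, Cohomogeneity one shrinking Ricci solitons: an analytic and numerical study, Asian J. Math. \textbf{17} (2013).
\bibitem{DJ} M.W. Davis and T. Januszkiewicz, Convex polytopes, Coxeter orbifolds and torus actions, Duke Math. J. \textbf{62} (1991).
\bibitem{D} D.M. DeTurck, Deforming metrics in the direction of their Ricci tensors, J. Differential Geom. \textbf{18} (1983).
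\bibitem{ELM} M. Eminenti, G. La Nave and C. Mantegazza, Ricci solitons: the equation point of view, Manuscripta Math. \textbf{127} (2008).
\bibitem{EST} R. Emparan, R. Suzuki and K. Tanabe, The large $D$ limit of general relativity, J. High Energy Phys. (2013), no. 6, 009.
\bibitem{FOW} A. Futaki, H. Ono and G. Wang, Transverse K\"ahler geometry of Sasaki manifolds and toric Sasaki-Einstein manifolds, J. Differential Geom. \textbf{83} (2009).
\bibitem{GL} S. Gitler and S. L\'opez de Medrano, Intersections of quadrics, moment-angle manifolds and connected sums, Geom. Topol. \textbf{17} (2013).
\bibitem{HKK} S. Hasui, D. Kishimoto and A. Kizu, The Stiefel-Whitney classes of moment-angle manifolds are trivial, Forum Math. \textbf{34} (2022).
\bibitem{KN} J.J. Kohn and L. Nirenberg, Degenerate elliptic-parabolic equations of second order, Comm. Pure Appl. Math. \textbf{20} (1967).
\bibitem{K} K. Kr\"oncke, Rigidity and infinitesimal deformability of Ricci solitons, J. Geom. Anal. \textbf{26} (2016).
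\bibitem{LS} M. Li and S. Sun, Compact toric Einstein four-manifolds, arXiv:2610.10425.
\bibitem{LZ} Y. Li and W. Zhang, Rigidity of complex projective spaces in Ricci shrinkers, Calc. Var. Partial Differential Equations \textbf{62} (2023).
\bibitem{O} T. Ozuch, Positive Einstein metrics on infinitely many four-manifolds, arXiv:2610.08052.
\bibitem{P} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem{SL} P. Stevenhagen and H.W. Lenstra, Jr., Chebotar\"ev and his density theorem, Math. Intelligencer \textbf{18} (1996).
\bibitem{WZ} M.Y. Wang and W. Ziller, Einstein metrics on principal torus bundles, J. Differential Geom. \textbf{31} (1990).
\bibitem{WZhu} X.-J. Wang and X. Zhu, K\"ahler-Ricci solitons on toric manifolds with positive first Chern class, Adv. Math. \textbf{188} (2004).
\bibitem{W} H. Whitney, Differentiable even functions, Duke Math. J. \textbf{10} (1943).
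\end{thebibliography}

\end{document}
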